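\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\CM}{\mathbb C}
\newcommand{\HM}{\mathbb H}
\newcommand{\OM}{\mathbb O}
\newcommand{\KM}{\mathbb K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title[Liouville entropy on rank one locally symmetric spaces]{Liouville entropy on quaternionic and Cayley hyperbolic manifolds}
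\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the locally symmetric metric of a closed quaternionic or Cayley hyperbolic manifold is, up to isometry, a strict local maximum of the Liouville entropy among metrics of the same volume. On complex hyperbolic manifolds with $h^{1,1}\ge2$ it is a saddle point.
\vspace{0.5cm}

\noindent
2020 {\it Mathematics Subject Classification}. Primary 37D40, 53C24, 53C35
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Liouville entropy near locally symmetric metrics of negative curvature. Katok \cite{ka} proved that a negatively curved metric $g$ on a closed surface and a hyperbolic metric $g_0$ of the same area satisfy
\begin{equation}\label{katok}
h_L(g)\ \le\ h_L(g_0)=h_{\rm top}(g_0)\ \le\ h_{\rm top}(g),
\end{equation}
with strict inequalities unless $g$ is hyperbolic. The question arises whether \eqref{katok} persists in higher dimensions, when $g_0$ is locally symmetric of negative curvature and $g$ has the same volume. The inequality on the right is the theorem of Besson, Courtois and Gallot \cite{bcg}. The one on the left is false, even locally, on certain real hyperbolic manifolds, as shown by Flaminio \cite{fl} in dimension three and by Maubon \cite{ma} in higher dimensions. We treat the three other families of rank one spaces, for which the question was, to our knowledge, open.

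Here $h_{\rm top}$ is the topological entropy of the geodesic flow and $h_L$ is its entropy with respect to the Liouville measure. Katok's entropy conjecture states that the outer terms of \eqref{katok} agree only if $g$ is locally symmetric. It was proved near real and complex hyperbolic metrics by Humbert \cite{hu}, and a proof in general is given in the recent preprint \cite{oa}. As the real hyperbolic examples show, this statement does not compare $h_L(g)$ with $h_L(g_0)$.

Our main result is that the left inequality in \eqref{katok} holds near every closed quaternionic or Cayley hyperbolic metric, with equality only for metrics isometric to $g_0$ (Theorem \ref{main}). In contrast, it fails near every complex hyperbolic metric with $h^{1,1}\ge2$ (Theorem \ref{complex}). Our method is local, and the global inequality in the quaternionic and Cayley cases remains open.

The method resembles that of Moroianu and Semmelmann \cite{ms} on Killing forms on quaternion--K\"ahler manifolds. They simultaneously diagonalize commuting Casimir operators attached to the quaternionic structure, and use commutator relations with natural first order operators to reduce their problem to numerical conditions on the eigenvalues. We work with the Casimir operator of the isometry group and that of a quaternionic or octonionic line. The Hessian of the entropy is a quadratic expression in these two operators, and its sign is decided by comparing their spectra. The use of representation theory for such Hessians is due to Flaminio \cite{fl} in constant curvature. The passage from the Hessian to a local statement follows \cite{gkl} and \cite{hu}.

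The paper is organized as follows. Section 2 contains the variational formulas for the entropy. In Section 3 we decompose the symmetric tensors on a rank one space, and in Section 4 we introduce the natural operators and express the Hessian through them. Section 5 collects the representation theory, and Section 6 contains the proofs of the two theorems. The covariances in representations of $\mathrm{SO}_0(d,1)$ are computed in the Appendix.

\section{The Liouville Entropy of Negatively Curved Metrics}

Let $(M^n,g_0)$ be a closed connected manifold of negative curvature. We denote by $\varphi_t$ the geodesic flow on the unit tangent bundle $SM$, by $X$ its generator, and by $\la\cdot,\cdot\ra$ the Hermitian product for the Liouville probability measure. A symmetric $2$--tensor $S$ defines the function $f_S(v)=S(v,v)$ on $SM$.

We write $u\sim w$ if $u-w$ has zero integral over all closed orbits. The {\it covariance} of two H\"older functions of mean zero is
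$$\Cov(u,w)=\int_\R\la u\circ\varphi_t,w\ra\,dt .$$
We extend it to all H\"older functions by subtracting the means. It is positive semi--definite and only depends on the classes of $u$ and $w$ modulo $\sim$.

We study the functional
$$\cE(g)=h_L(g)\vol(M,g)^{1/n},$$
which is invariant under scaling and diffeomorphisms. The following facts are known.

\smallskip
(a) (\cite{co}, \cite{pp}.) For some $N_0$, the functional $\cE$ is of class $C^3$ on the negatively curved $C^{N_0}$ metrics. Structural stability gives H\"older functions $\ell_g>0$ and $\lambda_g$ on $SM$, which depend in a $C^2$ way on $g$ near $g_0$, with $\ell_{g_0}=1$. Their integrals over a closed orbit are the length and the logarithm of the unstable Jacobian of the homotopic closed $g$--geodesic. The pressure of $-\lambda_g$ is zero. If $m_g$ is the equilibrium state of $-\lambda_g$, then the normalization of $\ell_gm_g$ corresponds to the Liouville measure of $g$, and $h_L(g)=\int\lambda_g\,dm_g/\int\ell_g\,dm_g$. The pressure is analytic on H\"older functions. Its first two derivatives are the mean and the covariance for the equilibrium state.

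\smallskip
(b) (\cite[Lemma 2.1]{gkl}.) There is $C>0$ such that $\|S\|^2_{H^{-1/2}}\le C\Cov(f_S,f_S)$ whenever $S$ is divergence--free and $\int_M\tr S=0$.

\smallskip
(c) (\cite[Lemma 2.4]{gkl}.) Let $N\ge2$. If $g$ is close to $g_0$ in $C^{N+1}$, there is a diffeomorphism $\phi$ such that $\phi^*g-g_0$ is divergence--free and small in $C^N$.

\begin{prop}\label{second}
Assume that $\lambda_{g_0}$ is a constant $h$. Let $g_\e=g_0+\e S$ and denote derivatives in $\e$ by a dot. Then $g_0$ is a critical point of $\cE$, and
$$\frac{d^2}{d\e^2}\Big|_{\e=0}\log\cE(g_\e)=-\frac1h\Cov\Big(\dot\lambda,\ \dot\lambda-\frac h2f_S\Big).$$
\end{prop}

\begin{proof}
Write $\bar\ell$ and $\bar\lambda$ for the means with respect to $m_\e=m_{g_\e}$, and $\Cov_\e$ for the covariance of $m_\e$. Since the pressure vanishes identically, $\int\dot\lambda\,dm_\e=0$. By the first variation formula for the length, $\bar\ell^{-1}\int\dot\ell\,dm_\e$ is the mean of $\frac12S(v,v)$ for the Liouville measure of $g_\e$. This mean equals $\frac1n\frac d{d\e}\log\vol(M,g_\e)$. For fixed $u$, the derivative of $\int u\,dm_\e$ is $-\Cov_\e(u,\dot\lambda)$. Together these give
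$$\frac d{d\e}\log\cE(g_\e)=\Cov_\e\big(\ell/\bar\ell-\lambda/\bar\lambda,\ \dot\lambda\big).$$
The first argument vanishes identically at $\e=0$. Its derivative there is $\dot\ell-\dot\lambda/h$ up to a constant, and $\dot\ell\sim\frac12f_S$.
\end{proof}

\section{Symmetric Tensors on Rank One Spaces}

From now on $(M,g_0)$ is a closed quotient of the hyperbolic space of dimension $m\ge2$ over $\KM=\CM$, $\HM$ or $\OM$, with $m=2$ if $\KM=\OM$. We put $d=\dim_\R\KM$, so $n=dm$, and normalize the sectional curvature to range over $[-4,-1]$. For $\KM=\CM$ we assume that $M$ is a complex manifold. Then $M=\Gamma\backslash G/K$, where $G$ is the identity component of the isometry group of the universal cover. We have
$$\Ric=-(n+3d-4)g_0,\qquad \lambda_{g_0}=h:=n+d-2 .$$

Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, with the invariant form which equals $g_0$ on $\fp$. We use the opposite of this form as scalar product on $\fk$. Elements of $\fg$ act on $L^2(\Gamma\backslash G)$ as skew--symmetric left invariant vector fields. Fix a unit vector $X\in\fp$, with stabilizer $K_0\subset K$. Then $SM=\Gamma\backslash G/K_0$, and $X$ generates the geodesic flow.

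Complete $X$ to an orthonormal basis of $\fp$ by vectors $Y_a$ with $(\ad X)^2Y_a=r_a^2Y_a$. Greek indices $\alpha$ denote the $d-1$ vectors with $r_a=2$. Together with $X$ they span the {\it line} $\KM X$. The index $i$ denotes the $n-d$ vectors with $r_a=1$, which span $\fs=(\KM X)^\perp$. There are orthonormal vectors $V_a\in\fk$ with
\begin{equation}\label{comm}
[X,Y_a]=r_aV_a,\qquad [X,V_a]=r_aY_a,\qquad [V_a,Y_a]=r_aX .
\end{equation}
The maps $\ad V_\alpha$ preserve $\KM X$ and $\fs$, and the maps $\ad V_i$ interchange them. Moreover
\begin{equation}\label{sym}
[V_\alpha,Y_i]=[V_i,Y_\alpha].
\end{equation}
Indeed, $[y,[y,Y_i]]=|y|^2Y_i$ for $y\in\KM X$, and \eqref{sym} follows by polarization and the Jacobi identity.

Let $\Delta$ be minus the Casimir operator of $G$. On the bundle defined by a representation of $K$, it is the standard Laplacian $\nabla^*\nabla+q(R)$ of \cite{sw} and \cite{ms}. Here $-q(R)=\Cas$ is the non--negative Casimir operator of $K$. So $\Delta$ is the Hodge Laplacian on forms and the Lichnerowicz Laplacian on symmetric tensors. It commutes with the divergence and with parallel bundle maps, and $\Delta f_S=f_{\Delta S}$.

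The lines cut each unit tangent sphere into Hopf spheres $S^{d-1}$. Let $\Omega^{k,j}$ be the space of smooth functions on $SM$ which are spherical harmonics of {\it degree} $k$ on the unit tangent spheres and of {\it fibre degree} $j$ on the Hopf spheres. The Laplacians of these spheres are $-\sum r_a^{-2}V_a^2$ and $-\frac14\sum V_\alpha^2$. Hence on $\Omega^{k,j}$ we have
\begin{equation}\label{vert}
-\sum V_\alpha^2=4j(j+d-2),\qquad \Xi:=-\sum V_i^2=k(k+n-2)-j(j+d-2),
\end{equation}
and $\Cas$ is the sum of these two numbers.

The symmetric $2$--tensors split as $\Sym^2\fp=\tau_0\oplus\tau_1\oplus\tau_2$, corresponding to $\Omega^{0,0}$, $\Omega^{2,0}$ and $\Omega^{2,2}$. The tensors in $\tau_0\oplus\tau_1$ are those which restrict to a multiple of the metric on every line. For $\KM=\HM$ we have, in the notation of \cite{ms},
$$\fp^\CM=H\otimes E,\qquad \tau_1^\CM=\Lambda^2_0E,\qquad \tau_2^\CM=\Sym^2H\otimes\Sym^2E .$$
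For $\KM=\OM$, the summands $\tau_1$ and $\tau_2$ are the representations of $\mathrm{Spin}(9)$ of dimensions $9$ and $126$. The next lemma is of the type proved in \cite{sw} for quaternion--K\"ahler manifolds.

\begin{lem}\label{gap}
Let $d\ge4$. Then $\Delta\ge0$ on symmetric $2$--tensors, and $\Delta\ge2n$ on sections of $\tau_1$.
\end{lem}

\begin{proof}
Let $\Theta$ be the parallel $d$--form of $M$, which is the Kraines form for $d=4$. Its stabilizer in $\mathfrak{gl}(\fp)$ is $\fk$ (see \cite{sa}, \cite{cor}). So the action $S\mapsto S\cdot\Theta$ is a parallel embedding of $\Sym^2\fp$ into the $d$--forms, where $\Delta\ge0$.

Let $\fk'=\mathfrak{sp}(m)$, resp. $\mathfrak{spin}(9)$, be the ideal of $\fk$ acting non--trivially on $\tau_1$. Let $\{Z_r\}$ be an orthonormal basis of $\fk'$, and put $B=-\sum Z_r\otimes Z_r$ on $\fp\otimes\tau_1$. The largest eigenvalue of $B$ is attained on the Cartan product, which is the $K$--type of $\Omega^{3,1}$. By \eqref{vert} it equals
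$$\tfrac12\big((3n+3d)-2n-(n+3d-4)\big)=2 .$$
Define $\kappa$ by $-\tr_\fp(\ad Z)^2=\kappa|Z|^2$ for $Z\in\fk'$. Then $\kappa=n\Cas_{\fk'}(\fp)/\dim\fk'$. For $d=8$ this gives $\kappa=16$. For $d=4$, the Casimir eigenvalues of $E$ and $\Lambda^2_0E$ are in the ratio $(2m+1):4m$ by \cite[Appendix]{ms}, and $\Cas(\tau_1)=8m$. So $\Cas_{\fk'}(\fp)=4m+2$ and $\kappa=8$.

Let $\psi$ be a section of $\tau_1$ and let $\{y_s\}$ be an orthonormal basis of $\fp$. We integrate by parts and use $\sum_s[y_s,[Z_r,y_s]]=-\kappa Z_r$. This gives
$$\la B\nabla\psi,\nabla\psi\ra=\tfrac\kappa2\Cas(\tau_1)\|\psi\|^2=\kappa n\|\psi\|^2 .$$
Thus $\|\nabla\psi\|^2\ge4n\|\psi\|^2$, and $\Delta=\nabla^*\nabla-2n\ge2n$.
\end{proof}

\section{Natural Operators on the Unit Tangent Bundle}

Each line is tangent to a totally geodesic real hyperbolic space of dimension $d$ and curvature $-4$, which we call a {\it leaf}. Let $L\subset G$ be the connected subgroup generated by $X$ and the $Y_\alpha$. It is locally isomorphic to $\mathrm{SO}_0(d,1)$. On functions on $SM$, the Casimir operators of $G$ and $L$ give
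$$\Delta=-X^2-\sum_a(Y_a^2-V_a^2),\qquad \Delta^L=-X^2-\sum_\alpha(Y_\alpha^2-V_\alpha^2).$$
The operator $\Delta^L$ preserves the fibre degree. On $f_S$ it acts as the Lichnerowicz Laplacian of the restriction of $S$ to the leaves. The operators $X$, $\Delta$ and $\Delta^L$ commute, so $\Delta$ and $\Delta^L$ are also symmetric for $\Cov$. Subtracting the two formulas, we get
\begin{equation}\label{energy}
\la\Delta^Lu,u\ra=\la\Delta u,u\ra+\la\Xi u,u\ra-\sum_i\|Y_iu\|^2 .
\end{equation}

The operator $X$ changes both $k$ and $j$ by $\pm1$. We write $X=X_++X_-$ according to the change of the {\it fibre} degree, so that $X_+^*=-X_-$. The component of $u$ in $\Omega^{k,j}$ is denoted by $u_{k,j}$. The first formula below is the Pestov identity, written for one root vector at a time.

\begin{lem}\label{pestov}
For every index $a$ and every smooth function $u$ on $\Gamma\backslash G$,
\begin{equation}\label{pes}
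\mathrm{Re}\,\la[-V_a^2,X]u,Xu\ra=r_a^2\big(\|Y_au\|^2+\|V_au\|^2\big).
\end{equation}
On functions of fibre degree $j$,
\begin{equation}\label{leaf}
\Delta^L=-(2j+d)X_-X_++(2j+d-4)X_+X_--8j(j+d-2).
\end{equation}
\end{lem}

\begin{proof}
The operator $W=V_aY_a+Y_aV_a$ is symmetric. By \eqref{comm} it satisfies $[-V_a^2,X]=r_aW$ and $[X,W]=2r_a(Y_a^2+V_a^2)$. Since $\mathrm{Re}\la Wu,Xu\ra=-\frac12\la[X,W]u,u\ra$, we obtain \eqref{pes}.

Let $u$ have fibre degree $j$. Summing \eqref{pes} over $\alpha$ and using \eqref{vert} gives
$$\sum\big(\|Y_\alpha u\|^2+\|V_\alpha u\|^2\big)=(2j+d-1)\|X_+u\|^2-(2j+d-3)\|X_-u\|^2 .$$
We add $\|Xu\|^2-2\sum\|V_\alpha u\|^2$ to both sides and polarize to get \eqref{leaf}.
\end{proof}

\begin{lem}\label{moments}
Let $f\in\Omega^{2,2}$ satisfy $\|f\|=1$, $\Delta f=\nu f$ and $(Xf)_{1,1}=0$. Put $\bar x=\la\Delta^Lf,f\ra$. Then
\begin{align}
\bar x&=(d+4)\|Xf\|^2-(2d+4)\|X_-f\|^2-16d,\label{m1}\\
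\nu-\bar x&=(n-d)\big(\|Xf\|^2-4\big)+(2d+4)\|X_-f\|^2,\label{m2}\\
\|Xf\|^2&=4+\frac{\nu+12d-16}{n+4}.\label{m3}
\end{align}
\end{lem}

\begin{proof}
Equation \eqref{m1} follows from \eqref{leaf} with $j=2$. By assumption $X_+f\in\Omega^{3,3}$ and $X_-f\in\Omega^{3,1}$. The eigenvalues of $\Xi$ on $f$, $X_+f$ and $X_-f$ are $2(n-d)$, $3(n-d)$ and $3n-d+4$. Summing \eqref{pes} over $i$ gives
$$\sum\|Y_if\|^2+2(n-d)=(n-d)\|X_+f\|^2+(n+d+4)\|X_-f\|^2 .$$
With \eqref{energy} this is \eqref{m2}. The sum of \eqref{m1} and \eqref{m2} is \eqref{m3}.
\end{proof}

We can now compute the Hessian of the entropy in terms of
$$T:=\Delta-\tfrac12\Delta^L .$$
The linearization of the unstable Jacobian was computed in \cite{fl} in constant curvature, and in a different form in \cite{hu} for all rank one spaces.

\begin{prop}\label{hess}
For $g_\e=g_0+\e S$ and $f=f_S$ we have $\dot\lambda\sim-\frac14Tf$ at $\e=0$. Consequently
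$$\frac{d^2}{d\e^2}\Big|_{\e=0}\log\cE(g_\e)=-\frac1{16h}\big(\Cov(Tf,Tf)+2h\Cov(Tf,f)\big).$$
\end{prop}

\begin{proof}
Along a closed unit speed $g_\e$--geodesic with velocity $v$, put $\cR=-R(\cdot,v)v$ on $v^\perp$ and $A=\cR^{1/2}$. Let $U$ be the unstable solution of $U'+U^2=\cR$. The logarithm of the unstable Jacobian is $\int\tr U$. As in \cite{os}, the Riccati equation gives
$$\tr U=\tr A+\tfrac12\tr\big((U-A)U^{-1}(U-A)\big)-\tfrac12(\log\det U)' .$$
At $\e=0$ we have $U=A$, so the middle term is $O(\e^2)$. Also $\tr A\equiv h$ on $SM$ at $\e=0$. Therefore $\dot\lambda\sim\frac h2f+F$, where $F(v)$ is the derivative of $\tr A$ at $v/|v|_{g_\e}$.

Regard $\cR$ as an endomorphism of $T_xM/\R v$. Let $P$ be the orthogonal projection onto $\KM v/\R v$. At $\e=0$ we have $A^{-1}=1-\frac12P$, so
$$F=\tfrac12\tr\dot\cR-\tfrac14\tr(P\dot\cR).$$
Here $\tr\cR=-\Ric(v,v)/g_\e(v,v)$. Since $\dot P$ is off--diagonal, $\tr(P\dot\cR)$ is the derivative of $\tr(P\cR)$. By the Gauss equation, $\tr(P\cR)$ agrees up to $O(\e^2)$ with $-\Ric(v,v)/g_\e(v,v)$ computed for the metric induced by $g_\e$ on the leaf.

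The variation of the Ricci tensor is half the Lichnerowicz Laplacian of $S$ plus a symmetrized covariant derivative \cite[1.174]{be}. The latter integrates to zero over closed geodesics. We apply this to $M$ and to the leaves, whose Einstein constant is $-4(d-1)$:
$$F\sim-\tfrac14\big(\Delta+2(n+3d-4)\big)f+\tfrac18\big(\Delta^L+8(d-1)\big)f=-\tfrac14Tf-\tfrac h2f .$$
The second statement now follows from Proposition \ref{second}.
\end{proof}

\section{Representation Theoretical Results}

The space $L^2(\Gamma\backslash G)$ is a Hilbert sum of irreducible representations of $G$. Each summand is preserved by the flow and by the operators of Section 4, and $\Delta$ acts on it by a scalar. Different summands are orthogonal for $\Cov$. We first bring the tensors in one summand into a normal form.

\begin{lem}\label{split}
Let $d\ge4$, let $\pi$ be an irreducible summand, and let $f\in\pi$ belong to $\Omega^{0,0}\oplus\Omega^{2,0}\oplus\Omega^{2,2}$. Then there is $\xi\in\pi\cap\Omega^{1,1}$ such that $f'=f-X\xi$ satisfies one of the following conditions:
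$${\rm(A)}\quad f'\in\Omega^{0,0}\oplus\Omega^{2,0};\qquad\qquad{\rm(B)}\quad f'\in\Omega^{2,2}\ \text{ and }\ (Xf')_{1,1}=0 .$$
\end{lem}

\begin{proof}
The map $D:\xi\mapsto(X\xi)_{2,2}$ acts between the finite dimensional spaces $\pi\cap\Omega^{1,1}$ and $\pi\cap\Omega^{2,2}$. Its adjoint $u\mapsto-(Xu)_{1,1}$ is a multiple of the divergence. If $\pi$ contains neither $\tau_0$ nor $\tau_1$, then $D\xi=X\xi$, and projecting $f$ onto $\ker D^*$ gives (B). Suppose now that $\pi$ contains $\tau_0$ or $\tau_1$. We show that $D^*$ is injective. Then $D$ is onto, which gives (A).

Assume that $\pi$ contains a divergence--free section $S\ne0$ of $\tau_2$, with $\Delta S=\nu S$. By Casselman's subrepresentation theorem \cite[Theorem 8.37]{kn}, the $K$--finite vectors of $\pi$ embed into a principal series induced from an irreducible representation $\sigma$ of $K_0$. By Frobenius reciprocity, $\sigma$ occurs both in $\tau_2$ and in $\tau_0\oplus\tau_1$.

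For $d=4$, the group $K_0$ is $\mathrm{Sp}(1)\cdot\mathrm{Sp}(m-1)$, and $E=H\oplus E'$. Thus $\fs^\CM=H\otimes E'$ and
\begin{align*}
\tau_1^\CM&=\CM\oplus\fs^\CM\oplus\Lambda^2_0E',\\
\tau_2^\CM&=\CM\oplus\Sym^2H\oplus\Sym^4H\oplus\fs^\CM\oplus(\Sym^3H\otimes E')\oplus(\Sym^2H\otimes\Sym^2E').
\end{align*}
For $d=8$ we have $K_0=\mathrm{Spin}(7)$ and, in terms of dimensions, $\fs=8$, $\tau_1=1+8$ and $\tau_2=1+7+27+8+48+35$. In both cases $\sigma$ is trivial or equal to $\fs^\CM$, and it occurs once in $\tau_2^\CM$.

Let $\eta_0$ be the diagonal tensor with entries $d-1$ on $X$, $-1$ on the $Y_\alpha$ and $0$ on $\fs$. It is orthogonal to $\tau_0\oplus\tau_1$, so it spans the trivial summand of $\tau_2$. Fix one index $i_0$ and put $w=Y_{i_0}$. The tensor $\eta_1=-V_{i_0}\cdot\eta_0$ lies in the summand $\fs$ of $\tau_2$. By \eqref{sym}, it satisfies
$$\eta_1(X,z)=(d-1)\la w,z\ra,\qquad \eta_1(Y_\alpha,z)=\la[V_\alpha,w],z\ra\qquad(z\in\fs).$$

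Compose the embedding with a suitable linear form on $\sigma$. This turns $S$ into a $K$--equivariant function $\tilde S:G\to\tau_2^\CM$ whose value $\eta$ at the identity is $\eta_0$ or $\eta_1$. It is left invariant under the nilpotent group generated by the $Y_a+V_a$, and $\tilde S(\exp(tX))=e^{st}\eta$ for some $s\in\CM$. Moreover it is divergence--free and $\Delta\tilde S=\nu\tilde S$.

At the identity we have $\nabla_X\tilde S=s\eta$ and $\nabla_{Y_a}\tilde S=V_a\cdot\eta$. Since $\sum r_a=h$, the vanishing of the divergence reads
$$(s-h)\,\eta(X,y)=\sum_a\eta(Y_a,[V_a,y])\qquad\text{for all }y\in\fp .$$
For $\eta=\eta_0$ and $y=X$ this gives $s=h+2$. For $\eta=\eta_1$ we take $y=w$. By \eqref{sym} we have $\la[V_i,w],Y_\alpha\ra=\la[V_\alpha,w],Y_i\ra$, and we find
$$(d-1)(s-h)=d-1+2\sum_\alpha|[V_\alpha,w]|^2 .$$
In both cases $s$ is real and $s>h$. On the other hand, $Y_a^2-V_a^2=(Y_a+V_a)(Y_a-V_a)-r_aX$, so that
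$$\nu=s(h-s)-\Cas_{K_0}(\sigma)<0 .$$
This contradicts Lemma \ref{gap}.
\end{proof}

Next we restrict to the subgroup $L$. The following lemma expresses the covariance through the spectral measure of $\Delta^L$, with spectral variable $x$. It is proved in the Appendix.

\begin{lem}\label{spec}
Let $f$ be a smooth function of mean zero on $SM$, and let $P$ be a real polynomial.

{\rm(i)} There is a positive decreasing function $c$ on $(0,\infty)$ with the following property. If $f$ has fibre degree $0$, then its spectral measure $\mu$ is carried by $(0,\infty)$, and $\Cov(P(\Delta^L)f,f)=\int Pc\,d\mu$.

{\rm(ii)} Let $d\ge4$ and let $f$ have fibre degree $2$. Then $f=f_0+f_1+f_2$, where the $f_p$ lie in mutually orthogonal $L$--invariant subspaces. Their spectral measures $\mu_0$, $\mu_1$, $\mu_2$ are carried by $[0,\infty)$, $[0,\infty)$ and $[-4d,\infty)$. We have $-X_+X_-f_p=A_p(\Delta^L)f_p$, where
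$$A_0=\frac{2(d-1)(x+4d)}{d(d+2)},\qquad A_1=\frac{x+8(d-1)}{d+2},\qquad A_2=0 .$$
The spectral measure of $X_-^2f$ is $\frac xdA_0\,\mu_0$. Finally,
$$\Cov(P(\Delta^L)f,f)=\int Pc_0\,d\mu_0+\int Pc_2\,d\mu_2 ,$$
where $c_0$ and $c_2$ are positive decreasing functions on $[0,\infty)$ and $[-4d,\infty)$, and
\begin{equation}\label{ratio}
c_0(x)\le c_2(x)\le\tfrac{2d}{d+1}\,c_0(x)\qquad\text{for }x\ge0 .
\end{equation}
\end{lem}

\section{The Liouville Entropy near Rank One Metrics}

We are now ready for the main result.

\begin{thm}\label{main}
Let $(M,g_0)$ be a closed quaternionic hyperbolic manifold of dimension at least $8$, or a closed Cayley hyperbolic manifold. There are $N\in\mathbb N$ and $\delta,\gamma_0>0$ with the following property. For every smooth metric $g$ with $\|g-g_0\|_{C^{N+1}}<\delta$, there are a diffeomorphism $\phi$ and a constant $t>0$ such that
$$\cE(g)\le\cE(g_0)-\gamma_0\,\|t\phi^*g-g_0\|^2_{H^{3/2}} .$$
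In particular, if $g$ and $g_0$ have the same volume, then $h_L(g)\le h_L(g_0)$, with equality only if $g$ is isometric to $g_0$.
\end{thm}

\begin{proof}
The heart of the proof is the following estimate.

\begin{lem}\label{key}
There is $\gamma_1>0$ such that, whenever $\Delta S=\nu S$, the function $f=f_S$ satisfies
$$\Cov(Tf,f)\ge\gamma_1(1+\nu)\Cov(f,f).$$
\end{lem}

\begin{proof}
By Lemma \ref{gap} we have $\nu\ge0$. We may assume that $f$ lies in a non--trivial irreducible summand $\pi$. Neither side changes if we subtract $X\xi$ from $f$. So by Lemma \ref{split} we may assume that $\|f\|=1$ and that $f$ satisfies (A) or (B). Note that $2Tf=(2\nu-\Delta^L)f$. Put $x_0=\nu+4(n+2)$. We will show that
\begin{align}
\Cov\big((x_0-\Delta^L)f,f\big)&\ge0&&\text{for all }\nu,\label{high}\\
\Cov\big((2\nu-\Delta^L)f,f\big)&>0&&\text{for }\nu\le4(n+2).\label{low}
\end{align}
These two statements imply the lemma. Indeed, \eqref{high} gives
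$$2\Cov(Tf,f)\ge\big(\nu-4(n+2)\big)\Cov(f,f),$$
which suffices for $\nu>4(n+2)$ because the spectrum of $\Delta$ is discrete. The remaining eigentensors span a finite dimensional space. By \eqref{low}, the form $\Cov(T\cdot,\cdot)$ is positive definite on this space modulo the null space of $\Cov$.

We will repeatedly use that a decreasing function $\chi$ satisfies
\begin{equation}\label{cheb}
(y-x)\chi(x)\ge(y-x)\chi(y)\qquad\text{for all }x,y\text{ in its domain}.
\end{equation}

\smallskip
{\bf Case 1: $f$ satisfies (A).} By \eqref{vert} and \eqref{energy},
$$\la\Delta^Lf,f\ra=\nu+2n\|f_{2,0}\|^2-\sum\|Y_if\|^2 .$$
The last sum is positive. Otherwise $f$ would be invariant under a non--compact subgroup of $G$, hence constant by Moore's ergodicity theorem. If $f_{2,0}\ne0$, then $\nu\ge2n$ by Lemma \ref{gap}. If $f_{2,0}=0$, then $\nu>0$. In both cases $\la\Delta^Lf,f\ra<y$ for $y=2\nu$ and for $y=x_0$. Lemma \ref{spec} (i) and \eqref{cheb} give
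$$\Cov\big((y-\Delta^L)f,f\big)\ge c(y)\la(y-\Delta^L)f,f\ra>0 .$$
This proves \eqref{high} and \eqref{low}.

\smallskip
{\bf Case 2: $f$ satisfies (B).} We prove the two inequalities separately.

\smallskip
{\bf a)} {\it Proof of \eqref{high}.} The component $f_1$ does not contribute to the covariance. We remove it by considering
$$u=\big(\Delta^L+8(d-1)\big)f+(d+2)X_+X_-f,\qquad w=X_-^2f .$$
By Lemma \ref{spec} (ii), the spectral measures of $u$ and $w$ are
$$\big(x+8(d-1)\big)^2\mu_2+\Big(\frac{d-2}d\,x\Big)^2\mu_0\qquad\text{and}\qquad\frac xdA_0\,\mu_0 .$$
Both functions lie in $\pi$, and by \eqref{leaf} they are sums of spherical harmonics of degree at most $4$. On such functions $\Xi\le4(n+2)$. So \eqref{energy} yields
\begin{equation}\label{uw}
\la(x_0-\Delta^L)u,u\ra\ge0,\qquad\la(x_0-\Delta^L)w,w\ra\ge0 .
\end{equation}

Put $\beta=c_2(x_0)/(x_0+8(d-1))^2$. By \eqref{ratio}, and because $d\le8$,
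$$\beta\Big(\frac{d-2}d\,x_0\Big)^2\le\frac{2(d-2)^2}{d(d+1)}\,c_0(x_0)\le c_0(x_0).$$
Hence there is $\beta'\ge0$ such that both functions
$$c_2(x)-\beta\big(x+8(d-1)\big)^2,\qquad c_0(x)-\beta\Big(\frac{d-2}d\,x\Big)^2-\beta'\,\frac xdA_0(x)$$
vanish at $x_0$. They are decreasing on $[-4d,\infty)$ and $[0,\infty)$ respectively, so their products with $x_0-x$ are non--negative. We integrate these products against $\mu_2$ and $\mu_0$ and add:
$$\Cov\big((x_0-\Delta^L)f,f\big)\ge\beta\la(x_0-\Delta^L)u,u\ra+\beta'\la(x_0-\Delta^L)w,w\ra .$$
By \eqref{uw}, this proves \eqref{high}.

\smallskip
{\bf b)} {\it Proof of \eqref{low}.} Let $\nu\le4(n+2)$, and let $\theta=\|f_0\|^2+\|f_1\|^2$. We first show that $\theta\le\frac12$. The supports of the $\mu_p$ give $\bar x\ge-4d(1-\theta)$. Since $A_0$ and $A_1$ are at least $\frac{8(d-1)}{d+2}$ on $[0,\infty)$, we also have $\|X_-f\|^2\ge\frac{8(d-1)}{d+2}\theta$. Substituting in \eqref{m1}, we get
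$$(20d-16)\,\theta\le(d+4)\|Xf\|^2-12d .$$
By \eqref{m3}, $\|Xf\|^2\le8+\frac{12d-24}{n+4}$. For $d=4$ and $n\ge8$ this bound is at most $10$, so $\theta\le\frac12$. For $d=8$ and $n=16$ it equals $\frac{58}5$, so $\theta\le\frac3{10}$.

Put $r=c_0(2\nu)/c_2(2\nu)$. By \eqref{ratio} we have $0<r\le1$. We use \eqref{cheb}, and then that $x\ge0$ on the supports of $\mu_0$ and $\mu_1$:
\begin{align*}
\frac{\Cov\big((2\nu-\Delta^L)f,f\big)}{c_2(2\nu)}&\ge\int(2\nu-x)\,d(\mu_2+r\mu_0)\\
&=2\nu-\bar x-\int(2\nu-x)\,d\big(\mu_1+(1-r)\mu_0\big)\\
&\ge2\nu-\bar x-2\nu\theta\ \ge\ \nu-\bar x .
\end{align*}
Finally $\|Xf\|^2>4$ by \eqref{m3}, so $\nu-\bar x>0$ by \eqref{m2}. This proves \eqref{low}.
\end{proof}

We return to the theorem. Let $S$ be divergence--free with $\int_M\tr S=0$, and assume first that $\Delta S=\nu S$. Lemma \ref{key}, the Cauchy--Schwarz inequality and fact (b) of Section 2 give
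$$\Cov(Tf,Tf)\ge\gamma_1^2(1+\nu)^2\Cov(f,f)\ge\gamma_2(1+\nu)^{3/2}\|S\|^2_{L^2},$$
with $\gamma_2>0$ independent of $\nu$. Different eigenspaces are orthogonal for $\Cov$, and $T$ commutes with $\Delta$. So Proposition \ref{hess} yields $\gamma_3>0$ with
\begin{equation}\label{coercive}
d^2(\log\cE)_{g_0}(S,S)\le-\gamma_3\|S\|^2_{H^{3/2}}
\end{equation}
for all finite sums of such eigentensors. Put $N=3(N_0+n)$. By continuity, \eqref{coercive} holds for every divergence--free $S$ of class $C^N$ with $\int_M\tr S=0$.

Now let $g$ be close to $g_0$ in $C^{N+1}$. Choose $\phi$ as in fact (c), and choose $t$ close to $1$ such that $S=t\phi^*g-g_0$ satisfies $\int_M\tr S=0$. Then $S$ is divergence--free and small in $C^N$, and $\cE(g)=\cE(g_0+S)$. Since $g_0$ is a critical point, Taylor's formula gives
$$\log\cE(g)-\log\cE(g_0)\le-\tfrac12\gamma_3\|S\|^2_{H^{3/2}}+C\|S\|^3_{C^{N_0}} .$$
By Sobolev embedding and interpolation,
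$$\|S\|^3_{C^{N_0}}\le C'\|S\|^3_{H^{N_0+n}}\le C''\|S\|^2_{L^2}\|S\|_{C^N}.$$
For $\delta$ small the cubic term is absorbed, and the theorem follows.
\end{proof}

In the complex hyperbolic case $\Delta$ can have a kernel on $\tau_1$, and this changes the answer.

\begin{thm}\label{complex}
Let $(M,g_0)$ be a closed complex hyperbolic manifold of complex dimension $m\ge2$ with $h^{1,1}(M)\ge2$. Then the Hessian of $\cE$ at $g_0$ is indefinite. In particular, there are metrics $g$ arbitrarily $C^\infty$--close to $g_0$, of the same volume, with $h_L(g)>h_L(g_0)$.
\end{thm}

\begin{proof}
Here $d=2$ and $h=n\ge4$. A non--zero primitive harmonic real $(1,1)$--form defines a section $S$ of $\tau_1$ with $\Delta S=0$. Let $f=f_S$, with spectral measure $\mu$. Proposition \ref{hess}, Lemma \ref{spec} (i) and \eqref{cheb} give
$$64h\,d^2(\log\cE)_{g_0}(S,S)=\int x(4n-x)\,c(x)\,d\mu\ge c(4n)\int x(4n-x)\,d\mu .$$
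By \eqref{leaf} with $j=0$, the last integral equals $2\la(4n-\Delta^L)Xf,Xf\ra$. The function $Xf$ is non--zero, lies in $\ker\Delta$, and belongs to $\Omega^{3,1}\oplus\Omega^{1,1}$, where $\Xi\le3n+2$. By \eqref{energy} the integral is at least $2(n-2)\|Xf\|^2>0$. So the Hessian is positive on $S$.

Now take $S=fg_0$, where $f$ is an eigenfunction on $M$ with eigenvalue $\nu>0$. Then $\la\Delta^Lf,f\ra\le\nu\|f\|^2$ by \eqref{energy}. As in Case 1 above, $\Cov(Tf,f)>0$, so the Hessian is negative on $S$.
\end{proof}

\begin{rem}
The condition $h^{1,1}\ge2$ holds if $M$ contains a closed embedded totally geodesic complex hypersurface. Indeed, its normal bundle is negative, so its class is not a multiple of the K\"ahler class. Suitable finite covers of the standard arithmetic examples contain such hypersurfaces, in every dimension. For $m=2$, the identity $c_1^2=3c_2$ gives $h^{1,1}=\chi(\mathcal O_M)+b_1(M)$. So Theorem \ref{complex} applies to all closed complex hyperbolic surfaces except the fake projective planes. We do not decide the case $h^{1,1}=1$.
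\end{rem}

\appendix
\section{The computation of the covariances}

We prove Lemma \ref{spec}. The functions of mean zero in $L^2(\Gamma\backslash G)$ form a direct integral of irreducible unitary representations of $L$. The matrix coefficients of $K$--finite vectors of mean zero decay exponentially, at a uniform rate. So by \cite{chh}, almost every constituent is non--trivial, and its unit vectors of fibre degree at most $2$ satisfy a common exponential bound. By Fubini's theorem we may compute $\Cov$ in each constituent separately. We fix one of them, on which $\Delta^L$ acts by the scalar $x$.

We first treat spherical vectors. Consider the hyperbolic space of dimension $D\ge2$ and curvature $-4$. Its spherical function with eigenvalue $x=4s(D-1-s)>0$ is
$$\Phi(t)=B\big(\tfrac{D-1}2,\tfrac12\big)^{-1}\int_0^\pi(\cosh2t-\sinh2t\cos\vartheta)^{-s}\sin^{D-2}\vartheta\,d\vartheta ,$$
where $B$ is the Beta function and $0<\mathrm{Re}\,s<D-1$. The expression in parentheses equals $\sin\vartheta\cosh(2t-t_\vartheta)$ for some $t_\vartheta$. Hence
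\begin{equation}\label{beta}
\int_\R\Phi(t)\,dt=\frac{B(\frac s2,\frac12)\,B(\frac{D-1-s}2,\frac12)}{2B(\frac{D-1}2,\frac12)} .
\end{equation}
Let $c(x)$ be this number for $D=d$, and put $u_k=4k(k+d-1)$. The product formula for the Gamma function gives
\begin{equation}\label{prod}
\frac{c(x)}{c(x+y)}=\prod_{l\ge0}\frac{1+y/(x+u_{2l})}{1+y/(x+u_{2l+1})}\qquad(y\ge0).
\end{equation}
Each factor is at least $1$, so $c$ is decreasing. This proves (i).

Now let $d\ge4$, and assume that the constituent contains a vector of fibre degree $2$. It is classical that the types of the maximal compact subgroup of $L$ occur at most once. So each fibre degree contains at most one line of vectors fixed by the stabilizer of $X$. Let $p\in\{0,1,2\}$ be the smallest fibre degree which occurs. Starting from a unit vector $e_p$, define unit vectors $e_k$ and numbers $a_k\ge0$ by
$$Xe_k=a_ke_{k+1}-a_{k-1}e_{k-1},\qquad a_{p-1}=0 .$$
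Equation \eqref{leaf} becomes $(2k+d)a_k^2-(2k+d-4)a_{k-1}^2=x+8k(k+d-2)$. Its solution is
\begin{equation}\label{jacobi}
a_k^2=\frac{(k+1-p)(k+p+d-2)}{(2k+d-2)(2k+d)}\,\big(x+u_k+4p(p+d-3)\big).
\end{equation}

For $p\le1$ the operator $\Delta^L$ is a Hodge Laplacian on $p$--forms, so $x\ge0$. For $p=0$ we even have $x>0$, by non--triviality. For $p=2$ the vector $e_2$ corresponds to a trace--free and divergence--free tensor $S$ on the leaves. The Weitzenb\"ock formula for the exterior covariant derivative then reads $\|d^\nabla S\|^2=(x+4d)\|S\|^2$, so $x\ge-4d$. In particular $a_k>0$ for all $k\ge p$.

Let $f_p$ be the part of $f$ in the constituents of type $p$. We have $-X_+X_-e_2=a_1^2e_2$, and $a_1^2=A_p(x)$ by \eqref{jacobi}. For $p=0$ we have $X_-^2e_2=a_0a_1e_0$ with $a_0^2=x/d$, while $X_-^2e_2=0$ for $p\ge1$. It remains to compute the covariance of $e_2$.

For $p=1$ we have $a_1e_2=Xe_1$, so the covariance is zero. For $p=0$ we have $a_1e_2=a_0e_0+Xe_1$, so the covariance is
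$$c_0(x)=\frac{a_0^2}{a_1^2}\,c(x)=\frac{d+2}{2(d-1)}\,\frac x{x+4d}\,c(x).$$
The factor $x/(x+4d)$ cancels the term $l=0$ in \eqref{prod}. So $c_0(x)/c_0(x+y)$ is the same product over $l\ge1$, and $c_0$ extends to a positive decreasing function on $[0,\infty)$. Pairing each denominator with the next numerator, we also get
\begin{equation}\label{alt}
1\le\frac{c_0(x)}{c_0(x+y)}\le1+\frac y{x+8(d+1)} .
\end{equation}

For $p=2$, the sequence $(a_{k+2})_{k\ge0}$ in \eqref{jacobi} is that of the spherical representation in dimension $D=d+4$ with eigenvalue $x+16d$. The matrix coefficient of $e_2$ along the flow and the corresponding function $\Phi$ are real analytic and have the same Taylor series, so they coincide. (Compare the explicit solutions in \cite{ch}.) We apply \eqref{beta} and the identity $B(z+1,\frac12)=\frac{2z}{2z+1}B(z,\frac12)$. With $x'=x+8(d-1)$, the covariance is
$$c_2(x)=\frac{d(d+2)}{d^2-1}\,\frac{x'}{x'+4d}\,c(x')=\frac{2d}{d+1}\,c_0\big(x+8(d-1)\big).$$
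Thus $c_2$ is positive and decreasing on $[-4d,\infty)$. Finally, for $y=8(d-1)$ and $x\ge0$, the right hand side of \eqref{alt} is at most $\frac{2d}{d+1}$. This gives \eqref{ratio} and completes the proof. \qed

\end{document}
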